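# Mixing and simple Lyapunov spectrum for the Teichmüller flow on bundles of compact character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forni, Goldman, Lawton and Matheus proved that the non-Abelian Kontsevich–Zorich cocycle has no zero exponents at one special $\mathsf{SU}(2)$-representation over each of two Veech surfaces. We prove that its spectrum is nonzero and simple at almost every representation, over every $\mathsf{SL}(2,\mathbb R)$-invariant measure, in every genus $g\ge2$, and for every compact simply connected simple group. We also prove that the underlying flow is mixing.

## Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge 2$, and let $G$ be a compact, simply connected, simple Lie group, such as $\mathsf{SU}(2)$. The open stratum $X$ of $\mathrm{Hom}(\pi_1\Sigma,G)/G$ is a symplectic manifold of finite volume and dimension $2d$, where $d=(g-1)\dim G$. The mapping class group $\mathrm{Mod}$ acts on it ergodically [Go3, PX].

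Forni and Goldman [FG] turned this action into a flow. Let $\mathcal Q$ be the space of marked holomorphic quadratic differentials of area one, including squares of Abelian differentials. The group $\mathsf{SL}(2,\mathbb R)$ acts on $(\mathcal Q\times X)/\mathrm{Mod}$ through the first factor, and $g_t=\mathrm{diag}(e^t,e^{-t})$ lifts the Teichmüller flow. Its *fiber exponents* are the Lyapunov exponents of the tangent spaces $H^1(\Sigma,\mathfrak g_\rho)$ of $X$, with the Hodge norm. An ergodic $\mathsf{SL}(2,\mathbb R)$-invariant probability measure $\nu$ on $\mathcal Q/\mathrm{Mod}$ determines an invariant probability measure $\mu_\nu$, locally the product of $\nu$ and the normalized symplectic volume.

The flow is mixing when $\nu$ is the Masur–Veech measure of the principal stratum [FG]. The fiber exponents were studied by Forni, Goldman, Lawton and Matheus [FGLM]. For $G=\mathsf{SU}(2)$ they showed that no exponent vanishes at a certain representation with finite image over the Eierlegende Wollmilchsau, and at another over the Platypus. They raise the problem of passing from such periodic points to the symplectic measure, and the problem of proving mixing over other strata.

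Our results hold for every $g$, $G$ and $\nu$ as above.

**Theorem 1.** *The fiber exponents of $\mu_\nu$ satisfy*
$$1>\lambda_1>\lambda_2>\dots>\lambda_d>0>-\lambda_d>\dots>-\lambda_1>-1 .$$
*In particular $\mu_\nu$ is non-uniformly hyperbolic.*

**Theorem 2.** *The monodromy group of the support of $\nu$ acts ergodically on $X$, and the flow is mixing for $\mu_\nu$. In particular, the affine group of every Veech surface acts ergodically on $X$.*

Thus over the two surfaces of [FGLM], with $G=\mathsf{SU}(2)$, almost every representation has $6$, respectively $9$, distinct positive exponents. The representations of [FGLM] lie in a null set on which simplicity can fail: over the Wollmilchsau their six positive exponents all equal $1/2$ (Remark 5.1).

Ergodicity on $X$ was known for several large subgroups of $\mathrm{Mod}$: the Johnson subgroup for $\mathsf{SU}(2)$ [FM], the Torelli group [Bou], and monodromy groups of certain Lefschetz pencils [Ba]. Saadi [Sa] found a Veech group which, up to finite index, is not ergodic on the *representation* variety in genus two. His invariant function is not conjugation invariant, so it does not conflict with Theorem 2.

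The proof attaches to each Teichmüller disc the Lie algebra generated by its second fundamental form. This algebra lies in the algebraic hull of the cocycle, and it contains the nilpotent parts of multitwists (§2). These nilpotent elements are algebraic in $\rho$, so we can study them on the Hitchin component of the split real form, where length functions are proper. There we show that they generate the whole symplectic Lie algebra (§3). Theorem 2 is proved in §4 and Theorem 1 in §5.

Several ideas come from earlier work. Lemma 2.2 is a form of Filip's theorem of the fixed part [Fi], based on Forni's variational formulas [Fo]. Proposition 2.3 is an analogue of a theorem of Eskin, Filip and Wright [EFW]. The passage from Dehn twists to twist flows is due to Goldman and Xia [GX], and generating $\mathfrak{sp}$ by transvections is an argument of Kazhdan and Margulis. The simplicity criterion in the Appendix is due to Bader and Furman [BF].

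## 1. Background

### 1.1. Affine invariant manifolds

By Eskin–Mirzakhani [EM], applied to orientation covers, $\nu$ is the Lebesgue class measure on an affine invariant manifold. Write $q=\omega^2$ on $\hat\Sigma$, where $\hat\Sigma$ is $\Sigma$ if $q$ is a square and the orientation double cover otherwise. Pass to a connected finite cover $\mathcal M$ of the affine manifold on which we are given a level three structure, the form $\omega$, and a labelling of its zero set $Z$. In period coordinates the cone over $\mathcal M$ is open in $\mathcal T\otimes\mathbb R^2$, for a flat subbundle $\mathcal T\subset H^1(\hat\Sigma,Z;\mathbb R)$. The group $\mathsf{SL}(2,\mathbb R)$ acts on the factor $\mathbb R^2$.

Let $\Gamma<\mathrm{Mod}$ be the monodromy group of $\mathcal M$, and $\widetilde{\mathcal M}$ the corresponding connected $\Gamma$-cover. It suffices to prove both theorems for $\Gamma$ and for
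$$\Omega=(\widetilde{\mathcal M}\times X)/\Gamma .$$

**Lemma 1.1.** *(a) Some $q_0\in\widetilde{\mathcal M}$ is a union of horizontal cylinders, with core curves $\alpha_1,\dots,\alpha_k$ and moduli proportional to positive integers $n_i$, such that the multitwist $\tau=\prod T_{\alpha_i}^{n_i}$ lies in $\Gamma$.*

*(b) Let $\mathcal C=\{\phi\alpha_i:\phi\in\Gamma,\ 1\le i\le k\}$. Any two curves of $\mathcal C$ are both crossed by a third, and $\mathcal C$ contains a filling pair.*

*Proof.* (a) By Smillie–Weiss [SW], $\mathcal M$ contains a horizontally periodic surface. Let $R\subset\mathbb R^k$ be the smallest rational subspace containing its vector of moduli. The closure of its horocycle orbit consists of the surfaces obtained by twisting the cylinders by vectors of $R$. Since $\mathcal M$ has real linear equations, we may also change the moduli by small vectors of $R$ (compare [Wr]), and so make them rational. An element of the horocycle flow then acts as a multitwist with exponents proportional to the moduli. A power of it lies in $\Gamma$.

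(b) Suppose $\Gamma$ preserves a multicurve. Its flat length is then a function on $\mathcal M$ tending to infinity along almost every geodesic, contrary to Poincaré recurrence. So $\Gamma$ is infinite and irreducible, and it contains a pseudo-Anosov element $\phi$ by Ivanov's theorem [Iv]. For any curves $\gamma,\gamma'$ and large $n$, the pair $\phi^n\gamma,\gamma'$ fills. ∎

### 1.2. Character varieties and twist flows

Fix an invariant inner product on $\mathfrak g$ and a maximal torus $\mathbb T\subset G$ with Lie algebra $\mathfrak t$. Let $\mathbf G$ be the complexification of $G$. Let $X_{\mathbb C}$ be the space of classes of irreducible representations into $\mathbf G$ whose centralizer is the center. It is a smooth irreducible variety [Li] with an algebraic symplectic form [Go1].

The manifold $X$ is connected, and it is totally real of maximal dimension in $X_{\mathbb C}$. A holomorphic identity valid on an open subset of such a submanifold continues to all of $X_{\mathbb C}$. *Generic* will mean outside a countable union of proper analytic subsets. We put $V_\rho=T_\rho X$, and identify $\mathfrak{sp}(V)$ with the quadratic forms on $V$ under the Poisson bracket.

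Let $\gamma$ be an oriented simple closed curve. Where $\rho(\gamma)$ is regular semisimple, it is conjugate to $\exp\theta_\gamma(\rho)$ for a local holomorphic function $\theta_\gamma$ with values in $\mathfrak t_{\mathbb C}$. Branches of $\theta_\gamma$ differ by the Weyl group and by constants. Hence
$$N_\gamma=\langle d\theta_\gamma,d\theta_\gamma\rangle$$
is a rational section of $\mathfrak{sp}(TX_{\mathbb C})$. The vector $d\theta_\gamma(v)$ is the restriction of the class $v$ to $H^1(\gamma,\mathfrak g_\rho)$.

By Goldman [Go2], the Hamiltonian flow of $\langle s,\theta_\gamma\rangle$ is the *twist flow*, which reglues the flat bundle along $\gamma$ by $\exp(ts)$. Twist flows of disjoint curves commute. The Dehn twist $T_\gamma$ is the time-one map of $\frac12\langle\theta_\gamma,\theta_\gamma\rangle$. Let $W_\gamma$ be the span of the twist vectors; it is the image of $N_\gamma$.

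For a multicurve $\alpha$ write $\theta=(\theta_{\alpha_i})$, and write $\Phi^s$, $s=(s_i)$, for the simultaneous twist. By Mayer–Vietoris the spaces $W_{\alpha_i}$ are independent, and $\theta$ is a submersion, whenever $H^0(\Sigma\setminus\alpha,\mathfrak g_\rho)=0$. This holds at the Fuchsian points defined next, and therefore generically.

### 1.3. The Hitchin component

Let $\iota:\mathsf{SL}_2\to\mathbf G$ be the principal homomorphism. A *Fuchsian point* is the composition of $\iota$ with the lifted holonomy of a hyperbolic structure. Let $\mathcal H$ be a component of the character variety of the split real form that contains Fuchsian points. Let $\mathfrak a$ be a Cartan subspace of that form. When working on $\mathcal H$ we change the sign of $\langle\,,\rangle$, so that it is positive on $\mathfrak a$. We use three facts.

**(H1)** $\mathcal H$ is a contractible real analytic symplectic manifold, totally real of maximal dimension in $X_{\mathbb C}$ [Hi2]. Nontrivial elements of $\pi_1\Sigma$ have loxodromic images [La, FoG]. Up to a constant, the Jordan projection is an analytic branch $\theta_\gamma:\mathcal H\to\mathfrak a$. Twists by elements of $\mathfrak a$ preserve $\mathcal H$. We put $\ell_\gamma=\delta(\theta_\gamma)$, where $\delta$ is the sum of the positive roots.

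**(H2)** If $\beta,\beta'$ fill, then $\ell_\beta+\ell_{\beta'}$ is proper on $\mathcal H$.

Indeed, Hitchin representations are positively ratioed for every fundamental weight [BGLPW]. By Martone–Zhang [MZ], for each $\rho\in\mathcal H$ there is thus a geodesic current whose intersection number with every closed curve $\gamma$ is $\ell_\gamma(\rho)$. Currents with bounded intersection with a filling pair form a compact set [Bon]. So each $\ell_\gamma$ is bounded on a sublevel set of $\ell_\beta+\ell_{\beta'}$, and such a set is compact by [Pa].

**(H3)** Suppose $h\in\mathsf{SL}(2,\mathbb R)$ sends the geodesic $(0,\infty)$ to a disjoint geodesic sharing no endpoint with it. Then in any irreducible representation of $\mathbf G$, every matrix coefficient of $\iota(h)$ between two extremal weight vectors is nonzero.

Indeed, the product of the four entries of $h$ is positive. After multiplying on both sides by elements normalizing the diagonal torus of $\mathsf{SL}(2,\mathbb C)$, we may assume that all four are positive. This only permutes and rescales the coefficients in question. Now $\iota(h)$ is totally positive [Lu, §5]. The coefficients are products of generalized minors, and these are positive on totally positive elements [FZ].

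## 2. Hodge theory along Teichmüller discs

### 2.1. The Lie algebra of a disc

For $(q,\rho)\in\widetilde{\mathcal M}\times X$, the Hodge star is a complex structure $J_q\in\mathfrak{sp}(V_\rho)$. As a quadratic form it is a fixed multiple of the squared Hodge norm. It is real analytic in $(q,\rho)$, and it defines a holomorphic map from Teichmüller space to the Siegel space of $V_\rho$. In the flat coordinates of $q$,
$$\|v\|_{g_tq}^2=\inf_\eta\int\big(e^{-2t}|\eta_x|^2+e^{2t}|\eta_y|^2\big)\,dx\,dy. \tag{2.1}$$
Here $\eta=\eta_xdx+\eta_ydy$ runs over the representatives of $v$ that vanish near the zeros of $q$.

Define the symmetric operator $A_q\in\mathfrak{sp}(V_\rho)$ by $\frac d{dt}\big|_{t=0}\|v\|^2_{g_tq}=2\langle A_qv,v\rangle_q$. Then
$$\langle A_qv,v\rangle_q=\int\big(|\eta_y|^2-|\eta_x|^2\big)\,dx\,dy,$$
where $\eta$ is harmonic (compare [Fo] and [FGLM, §5]). So $\|A_q\|\le1$. Equality requires a nonzero harmonic form with $\eta_x\equiv0$ or $\eta_y\equiv0$. The other coefficient of such a form is parallel, and spans a $\rho$-invariant line in $\mathfrak g$. Hence
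$$\|A_q\|<1\quad\text{for generic }\rho. \tag{2.2}$$

By holomorphy, $dJ$ maps the tangent plane of the Teichmüller disc at $q$ onto $\mathfrak p_q=\mathrm{span}(A_q,J_qA_q)$. The elements of $\mathfrak p_q$ are symmetric and anticommute with $J_q$.

Let $\mathfrak h(q,\rho)\subset\mathfrak{sp}(V_\rho)$ be the Lie algebra generated by the differences $J_{sq}-J_q$, for $s\in\mathsf{SL}(2,\mathbb R)$. Equivalently, it is generated by the spaces $\mathfrak p_{sq}$. This definition and the next two lemmas apply equally to $H^1(\hat\Sigma;\mathbb R)\oplus V$ in place of $V$.

**Lemma 2.1.** *The algebra $\mathfrak h=\mathfrak h(q,\rho)$ is semisimple.*

*Proof.* For $B\in\mathfrak p_{sq}$ we have $[J_q,B]=[J_q-J_{sq},B]+2J_{sq}B\in\mathfrak h$. So $J_q=\exp(\frac\pi2J_q)$ normalizes $\mathfrak h$. The adjoint of $B\in\mathfrak{sp}$ is $-J_qBJ_q^{-1}$, so $\mathfrak h$ and its center are closed under adjoints. In particular the trace form is nondegenerate on $\mathfrak h$.

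If $B$ is central and symmetric, then $J_qB=\frac12[J_q,B]\in\mathfrak h$. Thus $0=[B,J_qB]=-2J_qB^2$, and $B=0$. So the center consists of skew operators, and the same holds at every point of the disc. The center is therefore trace-orthogonal to every $\mathfrak p_{sq}$, as well as to $[\mathfrak h,\mathfrak h]$. These span $\mathfrak h$, so the center is zero. ∎

**Lemma 2.2.** *Let $\mu$ be an $\mathsf{SL}(2,\mathbb R)$-invariant probability measure on $\Omega$. Let $L$ be an invariant measurable subbundle of a tensor construction on $V$. Then $\mathfrak h(x)L_x\subset L_x$ for almost every $x$.*

*Proof.* Taking an exterior power, we may assume that $L$ is a line. For $0\ne v\in L_x$ put $u_x(s)=\log\|v\|_{sx}-\log\|v\|_x$. This cocycle is bounded for $s$ in compact sets. So $s\mapsto\int u_x(s)\,d\mu(x)$ is a homomorphism $\mathsf{SL}(2,\mathbb R)\to\mathbb R$, and it vanishes.

For a symmetric operator $B$ and a unit vector $v$,
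$$\tfrac{d^2}{dt^2}\big|_{t=0}\log\|e^{tB}v\|=2\big(\|Bv\|^2-\langle Bv,v\rangle^2\big)\ge0,$$
with equality exactly when $v$ is an eigenvector of $B$. The map $J$ is holomorphic on the disc, hence harmonic. So the Laplacian of $u_x$ at the point $sx$ is $F(sx)$, where $F$ is a positive multiple of the sum of the expressions above for $B=A_q$ and $B=J_qA_q$.

The function $F$ on $\Omega$ is bounded and nonnegative. Apply Green's formula to $u_x$ on a hyperbolic disc of radius one and integrate over $x$. This gives $\int F\,d\mu=0$. By Fubini and continuity along discs, for almost every $x$ the line $L_x$ is preserved by all the spaces $\mathfrak p_{sq}$. ∎

### 2.2. Independence of the disc

**Proposition 2.3.** *For generic $\rho\in X$ there is a Lie algebra $\mathfrak h_\rho$ such that $\mathfrak h(q,\rho)\subset\mathfrak h_\rho$ for all $q\in\widetilde{\mathcal M}$, with equality for generic $q$.*

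*Proof.* Off a proper analytic subset of $\Omega$, the algebras $\mathfrak h(q,\rho)$ form an analytic subbundle. Let $\Pi\in\mathrm{End}(\mathfrak{sp}V)$ be the trace-orthogonal projection onto it. Its derivative in $q$ is an $\mathsf{SL}(2,\mathbb R)$-equivariant bundle map
$$S:\mathcal T\otimes\mathbb R^2\to\mathrm{End}(\mathfrak{sp}V).$$
We show that $S=0$.

Write $H^1(\hat\Sigma;\mathbb R)=\Lambda\oplus U$, where $\Lambda$ is spanned by $\mathrm{Re}\,\omega$ and $\mathrm{Im}\,\omega$, and $U$ is its symplectic complement. As a cocycle, $\Lambda$ is isomorphic to $\mathbb R^2$. The operator $A_q$ has eigenvalues $\pm1$ on $\Lambda$. By the argument for (2.2), it has norm less than $1$ on $U\oplus V$ for generic $\rho$.

Let $\tilde{\mathfrak h}$ be the algebra of the disc for $\Lambda\oplus U\oplus V$. We claim that it contains $\mathfrak{sl}(\Lambda)\oplus0$. It is semisimple and maps onto $\mathfrak{sl}(\Lambda)$. So it is a sum of ideals $\mathfrak s\oplus\mathfrak s'$, with $\mathfrak s\cong\mathfrak{sl}(\Lambda)$ and $\mathfrak s'$ trivial on $\Lambda$. Write $A_q=A+A'$ accordingly. If $\mathfrak s$ acts nontrivially on $U\oplus V$, then $A$ has an eigenspace $E$ there with integer eigenvalue at least $1$. The semisimple algebra $\mathfrak s'$ preserves $E$, so $A'$ has trace zero on $E$. Then $\mathrm{tr}(A_q|_E)\ge\dim E$, contradicting the norm bound. This proves the claim.

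Let $K\subset\mathcal T$ be the kernel of the map to absolute cohomology. It is a trivial flat bundle, because the zeros are labelled. The graph of $S$ over $K\otimes\mathbb R^2$ is an invariant subbundle of $(K\otimes\Lambda)\oplus\mathrm{End}(\mathfrak{sp}V)$. By Lemma 2.2 it is preserved by $\mathfrak{sl}(\Lambda)$. So if $(y,Sy)$ is in the graph, then so is $(By,0)$ for each $B\in\mathfrak{sl}(\Lambda)$. The vectors $By$ span $K\otimes\Lambda$, so $S$ vanishes there.

The map $S$ also vanishes in the directions tangent to $\mathsf{GL}^+(2,\mathbb R)$-orbits. It therefore descends to $U'\otimes\Lambda$, where $U'$ is the intersection of $U$ with the image of $\mathcal T$. The same argument with graphs gives $S=0$.

Thus, for generic $\rho$, the algebra $\mathfrak h(q,\rho)$ equals a fixed algebra $\mathfrak h_\rho$ for $q$ in some open set. By analytic continuation, $J_{sq}-J_q\in\mathfrak h_\rho$ for all $s$ and all $q\in\widetilde{\mathcal M}$. Equality holds wherever the dimension is maximal. ∎

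### 2.3. Cylinders

With the notation of Lemma 1.1, put $N=\sum n_iN_{\alpha_i}$.

**Lemma 2.4.** *For generic $\rho\in X$, the algebra $\mathfrak h_\rho$ contains $N$ and all its $\Gamma$-translates.*

*Proof.* Let $c_i$ and $m_i$ be the circumferences and moduli of the cylinders of $q_0$. By (2.1), as $t\to+\infty$ the quantity $e^{-2t}\|v\|^2_{g_{-t}q_0}$ decreases to $\inf_\eta\int|\eta_x|^2$. The Cauchy–Schwarz inequality on each closed leaf bounds this infimum below by $\sum m_i|d\theta_{\alpha_i}(v)|^2$.

Conversely, fix a representative $\eta$. On the $i$-th cylinder, $\eta=d\theta_{\alpha_i}(v)\,dx/c_i+df_i$, where $f_i$ is a section with bounded derivative. Let $\chi_\varepsilon(y)$ be a cutoff vanishing near the boundary of the cylinder and equal to $1$ outside its $\varepsilon$-collar. Subtract the forms $d(\chi_\varepsilon f_i)$ from $\eta$. The $x$-component of the new representative is bounded independently of $\varepsilon$, and equals $d\theta_{\alpha_i}(v)/c_i$ outside the collars. So the lower bound is the infimum.

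Hence $e^{-2t}(J_{g_{-t}q_0}-J_{q_0})$ converges to a nonzero multiple of $N$, and $N\in\mathfrak h(q_0,\rho)\subset\mathfrak h_\rho$. The same applies to each $\phi q_0$ with $\phi\in\Gamma$. ∎

## 3. The Lie algebra generated by multitwists

The $\Gamma$-translates of $N$ generate a Lie algebra over the field of rational functions on $X_{\mathbb C}$. It defines a $\Gamma$-invariant algebraic subbundle $\mathfrak k\subset\mathfrak{sp}(TX_{\mathbb C})$ over a Zariski open set. By Lemma 2.4,
$$\mathfrak k_\rho\subset\mathfrak h_\rho\otimes\mathbb C\quad\text{for generic }\rho\in X. \tag{3.1}$$
Put $D=\mathfrak k\cdot TX_{\mathbb C}$. Generically $D=\sum_{\gamma\in\mathcal C}W_\gamma$. Everything we prove for the multicurve $\alpha$ also holds for its $\Gamma$-translates.

### 3.1. Invariance under twist flows

**Lemma 3.1.** *The twist flows along curves of $\mathcal C$ preserve $\mathfrak k$, $D$, and every $\Gamma$-invariant measurable function on $X$. For any constants $c_i$, the Hamiltonian flow of $H_c=\frac12\sum n_i\langle\theta_{\alpha_i}-c_i,\theta_{\alpha_i}-c_i\rangle$ also preserves $\mathfrak k$.*

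*Proof.* Write $n\theta=(n_i\theta_{\alpha_i})$. The time-$t$ map of $H_c$ is $\rho\mapsto\Phi^{tn(\theta(\rho)-c)}(\rho)$. Its derivative at $\rho$ is
$$d\Phi^s\circ\exp(tN_\rho/2),\qquad s=tn(\theta(\rho)-c). \tag{3.2}$$
For $c=0$ and $t=m\in\mathbb Z$ this map is $\tau^m$.

On the part of $X$ where all $\rho(\alpha_i)$ are regular, $\Phi$ is an action of $\mathbb T^k$ preserving $\theta$. Since $\theta$ is generically a submersion, $\exp n\theta(\rho)$ generates a dense subgroup of $\mathbb T^k$ for generic $\rho$. So $\tau$ is ergodic on almost every orbit of $\Phi$. This proves the statement about functions.

Since $N_\rho\in\mathfrak k_\rho$, the factor $\exp(tN_\rho/2)$ preserves $\mathfrak k_\rho$. Invariance of $\mathfrak k$ under $\tau^m$ and (3.2) then give $\mathfrak k_{\Phi^s\rho}=\Phi^s_*\mathfrak k_\rho$ for a dense set of $s$, and hence for all small $s$. So the Lie derivatives of $\mathfrak k$ along the twist fields vanish on $X$, and by analytic continuation on $X_{\mathbb C}$. Invariance of $D$ follows. Invariance of $\mathfrak k$ under the flow of $H_c$ follows from (3.2). ∎

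### 3.2. The twist vectors span

**Lemma 3.2.** *The subspace $D_\rho$ is symplectic for generic $\rho$.*

*Proof.* It suffices to consider generic $\rho\in X$, where $D_\rho$ is defined over $\mathbb R$. Being $\Gamma$-invariant, $D$ defines an $\mathsf{SL}(2,\mathbb R)$-invariant subbundle over $\Omega$. By Lemmas 2.1 and 2.2, $D_\rho$ is $\mathfrak h_\rho$-invariant and has an invariant complement $D'$.

Each translate of $N$ lies in $\mathfrak h_\rho$, so it maps $D'$ into $D'\cap D_\rho=0$. The kernel of an element of $\mathfrak{sp}$ is the symplectic orthogonal of its image. So $D'\subset D_\rho^\perp$, with equality by dimension. ∎

**Proposition 3.3.** *Generically $D=TX_{\mathbb C}$.*

*Proof.* Let $e$ be the rank of $D$. Choose finitely many curves of $\mathcal C$ which include a filling pair and whose spaces $W_\gamma$ generically span $D$. Let $f=(f_j):\mathcal H\to\mathbb R^p$ list the coordinates of their functions $\theta_\gamma$. The map $f$ is proper by (H2). It has rank at most $e$, and generically $\ker df=D^\perp$.

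The twist flows preserve $D$, so the Hamiltonian field of $\{f_i,f_j\}$ lies in $D$. Thus $d\{f_i,f_j\}$ vanishes on $\ker df$ at generic points, and by continuity at all points of rank $e$.

The points of rank less than $e$ have an image of $e$-dimensional Hausdorff measure zero [Fe, 3.4.3]. The points where the matrix $(\{f_i,f_j\})$ has rank $e$ form a nonempty open set, by Lemma 3.2, and its image has positive measure. So one of the latter points lies in a fiber of $f$ consisting entirely of points of rank $e$.

Let $Y$ be the component of that fiber through that point. It is a closed manifold of dimension $2d-e$. The matrix $(\{f_i,f_j\})$ is constant on $Y$, so it has rank $e$ along all of $Y$. Hence $Y$ is a symplectic submanifold. But $\mathcal H$ is contractible, so its symplectic form is exact. By Stokes' theorem $Y$ is a point, and $e=2d$. ∎

### 3.3. Large twists and transvections

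**Lemma 3.4.** *Let $\alpha$ be any multicurve and $\beta$ any closed curve. For generic $x\in\mathcal H$, the function $F(s)=\ell_\beta(\Phi^sx)$ on $\mathfrak a^k$ satisfies*
$$\lim_{t\to+\infty}\frac{F(ts)}t=F_\infty(s):=\sum_i i(\alpha_i,\beta)\sum_{a>0}|a(s_i)|,$$
*where $a$ runs over the positive roots. The convergence holds whenever all $s_i$ are regular, and also in $L^1_{\rm loc}$.*

*Proof.* We may assume that $\beta$ meets $\alpha$. Put the curves in minimal position, with $m$ crossings. The holonomy of $\beta$ at $\Phi^sx$ is conjugate to
$$P(s)=h_1\exp(\pm s_{i_1})\,h_2\exp(\pm s_{i_2})\cdots h_m\exp(\pm s_{i_m}).$$
Here the $h_p$ are the holonomies of the arcs of $\beta$ between consecutive crossings, in frames diagonalizing the holonomies of the $\alpha_i$.

Work in the irreducible representation of highest weight $\delta$. Then $e^{F(s)}$ is the spectral radius of $P(s)$. The largest value of a weight on $\pm s_i$ is $\sum_{a>0}|a(s_i)|$. Therefore $0\le F\le F_\infty+\text{const}$.

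If all $s_i$ are regular, each of these largest values is attained by a single extremal weight. So $\mathrm{tr}\,P(ts)$ is a sum of exponentials in $t$ with a unique top term $Ce^{tF_\infty(s)}$. The constant $C$ is a product of extremal matrix coefficients of the $h_p$.

At a Fuchsian point, each $h_p$ is the image under $\iota$ of the relative position of two disjoint lifts of curves of $\alpha$. By (H3) all its extremal coefficients are nonzero. By analyticity they are nonzero for generic $x$. The trace now gives the matching lower bound for $F(ts)/t$, and dominated convergence finishes the proof. ∎

**Proposition 3.5.** *Generically $\mathfrak k=\mathfrak{sp}(TX_{\mathbb C})$.*

*Proof.* Fix a generic $x\in\mathcal H$, and let $\mathfrak n$ be the normalizer of $\mathfrak k_x$ in $\mathfrak{sp}(T_xX_{\mathbb C})$. For $\gamma\in\mathcal C$ and a root $a$, let $\xi_{\gamma,a}$ be the differential of $a(\theta_\gamma)$ at $x$.

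*Step 1: each square $\xi_{\gamma,a}^2$ lies in $\mathfrak n$.* We may assume $\gamma=\alpha_1$. Choose $\beta\in\mathcal C$ crossing $\alpha_1$.

Let $\mathcal P$ be the space of analytic germs at $x$ whose Hamiltonian flows preserve $\mathfrak k$. It is closed under Poisson brackets. If $f\in\mathcal P$ has a critical point at $x$, then its Hessian lies in $\mathfrak n$.

Let $u_1,\dots,u_r$ be linear coordinates of $\theta-\theta(x)$, orthonormal for the form $\sum n_i\langle\,,\rangle$. By Lemma 3.1, $\mathcal P$ contains $\ell_\beta$, the $u_j$, and $H=\frac12\sum u_j^2$. The operators $\partial_j=\{u_j,\cdot\}$ differentiate along the twist flows. They commute and annihilate the $u_l$. So for $f\in\mathcal P$,
$$\{H,\{H,f\}\}=\sum_{j,l}u_ju_l\,\partial_j\partial_lf\ \in\mathcal P .$$
This function vanishes to second order at $x$. Hence $\sum(\partial_j\partial_lf)(x)\,du_j\,du_l\in\mathfrak n$.

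Let $\mathfrak s$ be the space of real symmetric matrices $(b_{jl})$ with $\sum b_{jl}\,du_j\,du_l\in\mathfrak n$. Apply the last conclusion to all iterated derivatives $f=\partial^I\ell_\beta$. It shows that all Taylor coefficients at $0$ of the Hessian of $F(s)=\ell_\beta(\Phi^sx)$ lie in $\mathfrak s$. Since $F$ is analytic on $\mathfrak a^k$, its Hessian takes values in $\mathfrak s$ everywhere. The same is true of $F(ts)/t$. By Lemma 3.4 it is true of the distributional Hessian of $F_\infty$.

Near a generic point of the hyperplane $a(s_1)=0$, the function $F_\infty$ equals $i(\alpha_1,\beta)|a(s_1)|$ plus a linear function. So $\mathfrak s$ contains the rank one matrix $(\partial_ja(s_1)\,\partial_la(s_1))$. Since $\sum_j\partial_ja(s_1)\,du_j=n_1\xi_{\alpha_1,a}$, this proves Step 1.

*Step 2: $\mathfrak n=\mathfrak{sp}$.* The covectors $\xi_{\gamma,a}$ are nonzero, and by Proposition 3.3 they span the cotangent space. Join two of them by an edge when their Poisson bracket is nonzero. The spans of the connected components of this graph are mutually orthogonal. So they form a direct sum decomposition of the cotangent space.

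If $a$, $b$ and $a+b$ are roots, then $\xi_{\gamma,a}+\xi_{\gamma,b}=\xi_{\gamma,a+b}$, which forces these three covectors into one summand. The Dynkin diagram is connected, so all the covectors of a given curve lie in one summand.

If $\gamma$ crosses $\gamma'$, Lemma 3.4 shows that $\ell_{\gamma'}$ is not constant along the flow of $\ell_\gamma$. So $\{\ell_\gamma,\ell_{\gamma'}\}(x)\ne0$, and the two curves give the same summand. By Lemma 1.1(b) the graph is connected.

Finally, for covectors $\xi,\eta,\zeta$,
$$\{\xi^2,\eta^2\}=4\{\xi,\eta\}\,\xi\eta,\qquad\{\zeta^2,\xi\eta\}=2\{\zeta,\xi\}\,\zeta\eta+2\{\zeta,\eta\}\,\zeta\xi .$$
By induction along paths in the graph, $\mathfrak n$ contains the product of any two vertices. So $\mathfrak n=\mathfrak{sp}$.

Thus $\mathfrak k_x$ is a nonzero ideal of a simple Lie algebra, and the proposition follows. ∎

## 4. Ergodicity

Proposition 3.3 will show that invariant functions are locally constant off a proper subvariety. We must make sure that this subvariety does not disconnect $X$. Let $\sigma$ be the antiholomorphic involution of $X_{\mathbb C}$ induced by the conjugation of $\mathbf G$ that fixes $G$.

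**Lemma 4.1.** *(a) A nowhere vanishing regular function on $X_{\mathbb C}$ has constant modulus on $X$.*

*(b) Every $\sigma$-invariant divisor $B$ in $X_{\mathbb C}$ has a positive multiple that is principal.*

*Proof.* Non-Abelian Hodge theory [Hi1, Si] identifies $X_{\mathbb C}$ homeomorphically with the space of stable Higgs bundles $(E,\varphi)$ having only central automorphisms. Under this identification $\sigma$ is $\varphi\mapsto-\varphi$. The maps $\varphi\mapsto e^{it}\varphi$ give a homotopy from $\sigma$ to the identity. So $\sigma$ acts trivially on the cohomology of $X_{\mathbb C}$. Let $\bar X$ be a smooth projective compactification of $X_{\mathbb C}$.

(a) Given such a function $f$, put $h=f\cdot\overline{f\circ\sigma}$. The class of $df/f$ is purely imaginary, so $dh/h$ has class zero. Hence $h$ has order zero along every boundary divisor, and it is constant. On $X$ we have $h=|f|^2$.

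(b) The group $H^1(\bar X;\mathbb C)$ injects into $H^1(X_{\mathbb C};\mathbb C)$. The map $\sigma$ exchanges its $(1,0)$ and $(0,1)$ parts, because holomorphic one-forms are birational invariants. So $H^1(\bar X;\mathbb C)=0$ and $\mathrm{Pic}^0(\bar X)=0$.

Since $\sigma$ is antiholomorphic, $c_1(B)=\sigma^*c_1(B)=-c_1(B)$. So the rational class of the closure of $B$ in $\bar X$ is a combination of boundary divisors. A multiple of this closure is then linearly equivalent to a divisor supported on the boundary. ∎

*Proof of Theorem 2.* Consider the regular functions $\rho\mapsto\chi(\rho(\gamma))$, where $\gamma\in\mathcal C$ and $\chi$ is a character of $\mathbf G$. Let $Y\subset X_{\mathbb C}$ be the locus where their differentials fail to span. It is a subvariety invariant under $\Gamma$ and $\sigma$, and it is proper by Proposition 3.3.

The Hamiltonian flows on $X$ of the real and imaginary parts of these functions are made of twists along curves of $\mathcal C$. By Lemma 3.1 they preserve every bounded $\Gamma$-invariant function. Their fields span the tangent space at each point of $X\setminus Y$. So every such function is almost everywhere locally constant on $X\setminus Y$.

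Let $B$ be the union of the codimension one components of $Y$. By Lemma 4.1(b), a multiple of $B$ is the divisor of a regular function $P$. For $\phi\in\Gamma$, Lemma 4.1(a) gives $|P\circ\phi|=c_\phi|P|$ on $X$, with $c_\phi$ constant. Poincaré recurrence forces $c_\phi=1$.

So the analytic function $|P|^2$ on $X$ is $\Gamma$-invariant, hence locally constant off $Y$, hence constant. It is nonzero because $X$ is Zariski dense. Therefore $B$ does not meet $X$, and $Y\cap X$ has real codimension at least two in $X$. So $X\setminus Y$ is connected, and $\Gamma$ is ergodic.

For the flow we use the Hopf argument, as in [FG]. The measure on $\mathcal M$ has local product structure, and almost every local stable or unstable leaf is contracted in the corresponding time direction ([AG], [EM, §3]). Let $\varphi\in C_c(\Omega)$. The bundle $\Omega\to\mathcal M$ is flat. So the forward averages of $\varphi$ are constant on the sets (stable leaf)$\times\{\rho\}$, and the backward averages are constant on the sets (unstable leaf)$\times\{\rho\}$.

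The two averages are flow invariant and agree almost everywhere. For almost every $\rho$ they are therefore essentially locally constant in $q$, hence essentially constant on $\widetilde{\mathcal M}$. They then define a $\Gamma$-invariant function on $X$, which is constant. So $g_t$ is ergodic, and hence so is $\mathsf{SL}(2,\mathbb R)$. By the Howe–Moore theorem $g_t$ is mixing. ∎

## 5. The Lyapunov spectrum

*Proof of Theorem 1.* By (3.1) and Propositions 2.3 and 3.5, $\mathfrak h(q,\rho)=\mathfrak{sp}(V_\rho)$ almost everywhere.

The action of $\mathsf{SL}(2,\mathbb R)$ on $\Omega$ is ergodic by Theorem 2. So the cocycle $V$ has an algebraic hull in $\mathsf{Sp}(2d,\mathbb R)$ [Zi]. By Chevalley's theorem, the hull is the stabilizer of an invariant measurable line in a tensor construction on $V$. By Lemma 2.2 this line is preserved by $\mathfrak{sp}(V_\rho)$. So the hull is all of $\mathsf{Sp}(2d,\mathbb R)$.

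By Proposition A.1 the $2d$ exponents are distinct. They are symmetric about zero, so none vanishes. By (2.2), $\lambda_1\le\int\|A_q\|\,d\mu_\nu<1$. The exponents of the base, apart from the flow direction, are nonzero by [Fo]. ∎

**Remark 5.1.** Simplicity fails at some irreducible representations. In [FGLM, §7] the surface is $y^4=x(x-1)(x-\lambda)$. The adjoint local system is a sum of three real line bundles, each pulled back from a local system on the sphere with monodromy $-1$ at two of the four branch points.

Decompose the complexified cohomology under the deck group. The nonzero summands are the cohomology groups of six rank one local systems on the four-punctured sphere, with local monodromies $i,i,-i,-i$ in some order. By the formula of Eskin–Kontsevich–Zorich for cyclic covers [EKZ], each has exponents $\pm\frac12$. So the six positive exponents in [FGLM] all equal $\frac12$.

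**Remark 5.2.** For a compact simple group that is not simply connected, both theorems pass to the component of the trivial representation, which is a finite quotient of the variety treated here. We do not treat the other components, whose complexifications contain no Hitchin component. We also make no claim of uniform expansion at every point of $X$.

## Appendix A. A criterion for simplicity

The following result is stated by Bader and Furman in [BF], where proofs are sketched. We give a proof along their lines. Write $\mathsf S=\mathsf{Sp}(2d,\mathbb R)$.

**Proposition A.1.** *Let $\mathsf{SL}(2,\mathbb R)$ act ergodically on a probability space $\Omega$, preserving the measure. Let $c$ be a Borel cocycle with values in $\mathsf S$, uniformly bounded on compact subsets of $\mathsf{SL}(2,\mathbb R)$, whose algebraic hull is $\mathsf S$. Then the Lyapunov exponents of $c(g_t,\cdot)$ are distinct.*

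*Proof.* Let $P$ be the upper triangular subgroup and $P_0$ the diagonal subgroup. By Moore's theorem $g_1$ is ergodic. We use two facts from [Zi]. An equivariant measurable map from an ergodic space to a real algebraic $\mathsf S$-variety takes values in a single orbit. The algebraic hull of a cocycle over an amenable group is amenable.

Let $L$ be the hull of $c|_P$, and let $\phi:\Omega\to\mathsf S/L$ be $P$-equivariant. For $s\in\mathsf{SL}(2,\mathbb R)$ put $\phi_s(x)=c(s,x)^{-1}\phi(sx)$. This depends only on the coset $Ps$.

*Step 1: for almost every $x$, no nonzero polynomial on $\mathsf S$ vanishes on the cosets $\phi_s(x)$ for almost every $s$.* The polynomials of bounded degree that do vanish there form an equivariant family of subspaces of a finite dimensional $\mathsf S$-module. Since the hull is $\mathsf S$, these subspaces are submodules. A nonzero submodule has no common zero, so they are zero.

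*Step 2: $L$ has finite index in a Borel subgroup.* Let $w$ be the rotation by $\pi/2$. The map $(\phi,\phi_w)$ is $P_0$-equivariant, so it takes values in one orbit $O\subset(\mathsf S/L)^2$. Almost every pair of cosets $(Ps,Ps')$ has the form $(Ps_0,Pws_0)$. So $(\phi_s(x),\phi_{s'}(x))\in O$ almost surely. By Step 1, applied in each variable, $O$ is open. If $L_0\subset L$ is the stabilizer of a point of $O$, then
$$\dim\mathsf S=2\dim L-\dim L_0 .$$

For this step, change the trivialization so that $\phi$ is the identity coset. Then $c|_P$ takes values in $L$, and $\phi_w$ is a $P_0$-equivariant map to $L/L_0$. Let $L_u$ be the unipotent radical of $L$, and let $\psi$ be the projection of $\phi_w$ to $L/L_0L_u$. The group $L/L_u$ is amenable and reductive, so its adjoint group is compact. Hence $L/L_0L_u$ has an $L$-invariant metric.

For unipotent $u\in P$, the distribution of $\mathrm{dist}(c(u,x)\psi(x),\psi(ux))$ is unchanged when $u$ is conjugated by $g_t$. It concentrates at $0$ as $u\to1$, since measurable cocycles are continuous in measure. So this distance vanishes, and $\psi$ is $P$-equivariant. Minimality of $L$ now gives $\dim L_0L_u=\dim L$. Therefore
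$$\dim\mathsf S\le\dim L+\dim L_u .$$

By Borel–Tits [BT] there is a parabolic subgroup $Q\supset L$ with $L_u\subset Q_u$. Since $\dim Q+\dim Q_u=\dim\mathsf S$, the group $L$ has finite index in $Q$. So $Q$ is amenable, and it is a Borel subgroup because $\mathsf S$ is split.

*Step 3: the exponents are distinct.* The maps $\phi$ and $\phi_w$ now give complete flags $F^+$ and $F^-$, equivariant under the upper and lower triangular groups respectively. They are opposite because $O$ is open. So they define a $g_t$-invariant splitting into lines $E_1,\dots,E_{2d}$, with $F^+_j=E_1\oplus\dots\oplus E_j$. Let $\chi_j$ be the exponent of $E_j$, and fix $j<2d$.

Let $v_s=\left(\begin{smallmatrix}1&0\\ s&1\end{smallmatrix}\right)$. The flag $c(v_s,x)^{-1}F^+(v_sx)$ is opposite to $F^-(x)$. So it is the image of $F^+(x)$ under a unique unipotent element of $\mathsf S$ fixing $F^-(x)$. Let $b(x,s)\in\mathrm{Hom}(E_j,E_{j+1})$ be the corresponding entry of that element. Since $g_tv_sg_{-t}=v_{e^{-2t}s}$,
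$$\|b(x,e^{-2n}s)\|=e^{S_n(x)}\,\|b(g_{-n}x,s)\| .$$
Here $S_n$ is the $n$-th Birkhoff sum, for the map $g_{-1}$, of a bounded function with mean $\chi_{j+1}-\chi_j$.

By Step 1, $b(x,\cdot)$ is not almost everywhere zero. So there are $\varepsilon,R>0$ and a set $Y$ of positive measure such that, for $y\in Y$, we have $\|b(y,s)\|>\varepsilon$ on a subset of $[-R,R]$ of measure at least $\varepsilon$.

On the other hand, $s\mapsto c(v_s,x)^{-1}F^+(v_sx)$ is approximately continuous at almost every $s$, by Lebesgue's density theorem. By invariance of the measure, it is approximately continuous at $s=0$ for almost every $x$. For such $x$, the function $b(x,e^{-2n}\,\cdot\,)$ tends to zero in measure on $[-R,R]$.

It follows that $S_n(x)\to-\infty$ along the times $n$ at which $g_{-n}x\in Y$. Birkhoff's theorem excludes a positive mean. Atkinson's recurrence theorem [At] excludes mean zero, since it would give $|S_n(x)|<1$ at infinitely many such times, for almost every $x\in Y$. So $\chi_{j+1}<\chi_j$. ∎

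## References

- [At] G. Atkinson, *Recurrence of co-cycles and random walks*, J. London Math. Soc. 13 (1976).
- [AG] A. Avila, S. Gouëzel, *Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichmüller flow*, Ann. of Math. 178 (2013).
- [BF] U. Bader, A. Furman, *Boundaries, rigidity of representations, and Lyapunov exponents*, Proc. ICM 2014; arXiv:1404.5107.
- [Ba] I. Banerjee, *Monodromy action on character varieties for Lefschetz pencils*, arXiv:2608.01700.
- [BGLPW] J. Beyrer, O. Guichard, F. Labourie, B. Pozzetti, A. Wienhard, *Positivity, cross-ratios, photons, and the Collar Lemma*, arXiv:2409.06294.
- [Bon] F. Bonahon, *The geometry of Teichmüller space via geodesic currents*, Invent. Math. 92 (1988).
- [BT] A. Borel, J. Tits, *Éléments unipotents et sous-groupes paraboliques de groupes réductifs I*, Invent. Math. 12 (1971).
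- [Bou] Y. Bouilly, *On the Torelli group action on compact character varieties*, arXiv:2001.08397.
- [EFW] A. Eskin, S. Filip, A. Wright, *The algebraic hull of the Kontsevich–Zorich cocycle*, Ann. of Math. 188 (2018).
- [EKZ] A. Eskin, M. Kontsevich, A. Zorich, *Lyapunov spectrum of square-tiled cyclic covers*, J. Mod. Dyn. 5 (2011).
- [EM] A. Eskin, M. Mirzakhani, *Invariant and stationary measures for the SL(2,ℝ) action on moduli space*, Publ. Math. IHÉS 127 (2018).
- [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
- [Fi] S. Filip, *Semisimplicity and rigidity of the Kontsevich–Zorich cocycle*, Invent. Math. 205 (2016).
- [FoG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).
- [FZ] S. Fomin, A. Zelevinsky, *Double Bruhat cells and total positivity*, J. Amer. Math. Soc. 12 (1999).
- [Fo] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).
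- [FG] G. Forni, W. Goldman, *Mixing flows on moduli spaces of flat bundles over surfaces*, arXiv:1707.03099.
- [FGLM] G. Forni, W. Goldman, S. Lawton, C. Matheus, *Infinitesimal random dynamics of certain Veech groups on SU(2)-character varieties*, arXiv:2605.11298.
- [FM] L. Funar, J. Marché, *The first Johnson subgroups act ergodically on SU₂-character varieties*, arXiv:1206.2541.
- [Go1] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).
- [Go2] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).
- [Go3] W. Goldman, *Ergodic theory on moduli spaces*, Ann. of Math. 146 (1997).
- [GX] W. Goldman, E. Xia, *Ergodicity of mapping class group actions on SU(2)-character varieties*, arXiv:0901.1402.
- [Hi1] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).
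- [Hi2] N. Hitchin, *Lie groups and Teichmüller space*, Topology 31 (1992).
- [Iv] N. Ivanov, *Subgroups of Teichmüller Modular Groups*, AMS, 1992.
- [La] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).
- [Li] J. Li, *The space of surface group representations*, Manuscripta Math. 78 (1993).
- [Lu] G. Lusztig, *Total positivity in reductive groups*, in Lie Theory and Geometry, Birkhäuser, 1994.
- [MZ] G. Martone, T. Zhang, *Positively ratioed representations*, Comment. Math. Helv. 94 (2019).
- [Pa] A. Parreau, *Compactification d'espaces de représentations de groupes de type fini*, Math. Z. 272 (2012).
- [PX] D. Pickrell, E. Xia, *Ergodicity of mapping class group actions on representation varieties, I*, Comment. Math. Helv. 77 (2002).
- [Sa] F. Saadi, *Non-ergodicity on the SU(2)-character varieties*, arXiv:2404.00372.
- [Si] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety II*, Publ. Math. IHÉS 80 (1994).
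- [SW] J. Smillie, B. Weiss, *Minimal sets for flows on moduli space*, Israel J. Math. 142 (2004).
- [Wr] A. Wright, *Cylinder deformations in orbit closures of translation surfaces*, Geom. Topol. 19 (2015).
- [Zi] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
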